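\documentclass{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}

\newcommand{\eps}{\epsilon}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ee}{\mathrm{e}}

\begin{document}
\title{Constant-Time Oracles for Distances in Planar Graphs\\ and the Limits of Linear Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A distance oracle stores a graph so that the distance between two given vertices can be reported quickly, either exactly or within a factor $1+\eps$. We study how space and query time depend on $n$ and $\eps$ for weighted undirected planar graphs.

In 2011, Sommer obtained a space--time product of roughly $n\eps^{-1}\log n$. Later work removed either the factor $\log n$ or the polynomial dependency on $1/\eps$. We remove both, with constant query time, and prove a complementary lower bound.
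\begin{itemize}
\item For every fixed $\delta>0$ there is a $(1+\eps)$--approximate oracle with space $O(n+n\eps^{-\delta}/\log n)$ and query time $O(1)$, independent of $\eps$.
\item For every fixed $\delta>0$ there is an \emph{exact} oracle with space $O(n^{1+\delta})$ and query time $O(1)$.
\item With words of $\Theta(\log n)$ bits, space $O(n)$ and deterministic query time $O(1)$ are possible together \emph{if and only if} $1/\eps$ is at most polylogarithmic in $n$. Exact oracles of size $n\log^{O(1)}n$ need query time $\Omega(\log n/\log\log n)$. These lower bounds are unconditional.
\end{itemize}
\end{abstract}

\section{Introduction}

A \emph{distance oracle}~\cite{TZ05} replaces the distance matrix of a graph by a smaller data structure from which single entries can be recovered quickly. It is \emph{$(1+\eps)$--approximate} if its answer for $u,v$ always lies between $d(u,v)$ and $(1+\eps)d(u,v)$. Trees have exact oracles with linear space and constant query time. We ask how close undirected planar graphs come to this ideal.

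Thorup~\cite{Tho04} and Klein~\cite{Kle02} achieved space $O(n\eps^{-1}\log n)$ and query time $O(\eps^{-1})$. Sommer~\cite{Som11} (see also~\cite{KST13}) saved almost a factor $1/\eps$ in the product of the two, and for moderate edge lengths also most of the factor $\log n$. The two parameters have since been improved separately (Table~\ref{tab}). Le and Wulff-Nilsen~\cite{LW21} obtained the optimal dependency on $n$, with product $O(n\eps^{-4})$. Le~\cite{Le23} obtained a subpolynomial dependency on $1/\eps$, with more than $n\log n$ space. The known oracles whose query time is independent of $\eps$ use at least $n\eps^{-1}\log^2n$ space~\cite{GX19,LP19}.

For exact distances, space $n^{1+o(1)}$ suffices for query time $\log^{2+o(1)}n$~\cite{LoP21,CGL23}. Constant query time with truly subquadratic space has been known only for unweighted graphs, where the best bound is $O(n^{3/2+\delta})$~\cite{FMW21,FMW26}. Whether linear space and constant time are possible is asked in~\cite[Question~1]{LW21}. We know of no earlier superconstant lower bound.

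\begin{table}[h]
\begin{center}\small
\begin{tabular}{|l|l|l|l|}
\hline
Space & Query & Stretch & Reference\\ \hline\hline
$n^{1+o(1)}$ & $\log^{2+o(1)}n$ & $1$ & \cite{LoP21,CGL23}, also directed\\
$n\log^{2+o(1)}n$ & $n^{o(1)}$ & $1$ & \cite{LoP21,CGL23}, also directed\\
$O(n^{3/2+\delta})$ & $O(1)$ & $1$ & \cite{FMW21,FMW26}, unweighted\\ \hline
$O(n\eps^{-1}\log n)$ & $O(\eps^{-1})$ & $1+\eps$ & \cite{Tho04,Kle02}\\
$O(n)$ & $O(\eps^{-2}\log^2n)$ & $1+\eps$ & \cite{KKS11}\\
$\tilde O(n\log n)$ & $\tilde O(\eps^{-1})$ & $1+\eps$ & \cite{Som11,KST13}\\
$\tilde O(n\log\log n)$ & $\tilde O(\eps^{-1}+\log\log\log n)$ & $1+\eps$ & \cite{Som11}, moderate lengths\\
$n\eps^{-O(1)}\log^2n$ & $O(1)$ & $1+\eps$ & \cite{LP19}, as evaluated in \cite{Le23}\\
$O(n\eps^{-2})$ & $O(\eps^{-2})$ & $1+\eps$ & \cite{LW21}\\
$O(n\log n\,(\eps^{-o(1)}+\log^*n))$ & $\log^{2+o(1)}(1/\eps)$ & $1+\eps$ & \cite{Le23}\\
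$\tilde O(n\log n)$ & $\eps^{-o(1)}$ & $1+\eps$ & \cite{Le23}\\ \hline\hline
$O(n+n\eps^{-\delta}/\log n)$ & $O(1)$ & $1+\eps$ & Theorem~\ref{thm:main}\\
$n\log^{2+o(1)}(1/\eps)$ & $\eps^{-o(1)}$ & $1+\eps$ & Theorem~\ref{thm:transfer} with \cite{LoP21}\\
$O(n^{1+\delta})$ & $O(1)$ & $1$ & Theorem~\ref{thm:exact}\\ \hline
\end{tabular}
\end{center}
\caption{Oracles for undirected planar graphs. Here $\delta>0$ is an arbitrary constant, and $\tilde O(\cdot)$ suppresses factors polynomial in $\log(1/\eps)$ and $\log^*n$.\label{tab}}
\end{table}

Our upper bounds hold on a word RAM with words of $w\ge\log n$ bits, and space is counted in words. Edge lengths are positive integers. We require only that each length, and $\ceil{1/\eps}$, fit into $O(1)$ words. Hidden constants in the theorems are absolute.

\begin{theorem}\label{thm:main}
For every undirected planar graph on $n$ vertices, every $\eps\in(0,1)$ and every integer $h\ge1$, there is a $(1+\eps)$--approximate distance oracle with query time $2^{O(h)}$ and space $O(n+h^6n\eps^{-1/h}/w)$.
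\end{theorem}

With $h=\ceil{\sqrt{\log(2/\eps)}}$, the space--time product is $n\cdot2^{O(\sqrt{\log(2/\eps)})}$. With constant $h$, the oracle spends $O(w+\eps^{-1/h})$ bits per vertex. The next theorem shows that constant query time does require some power of $1/\eps$.

\begin{theorem}\label{thm:lower}
Suppose that every planar graph with $n$ vertices and lengths at most $n$ can be stored in $S\ge n$ cells of $w\ge\log S$ bits, so that a deterministic algorithm answers $(1+\eps)$--approximate distance queries by probing at most $t$ cells. Then
\[
t=\Omega\left(\frac{\log\min\{n,1/\eps\}}{\log(Sw/n)}\right).
\]
\end{theorem}

Together, the two theorems determine when planar graphs are as easy as trees.

\begin{corollary}
Let $w=\Theta(\log n)$ and $\eps=\eps(n)$. Undirected planar graphs have deterministic $(1+\eps)$--approximate oracles with space $O(n)$ and query time $O(1)$ if and only if $1/\eps\le\log^{O(1)}n$. Deterministic exact oracles of size $n\log^{O(1)}n$ have query time $\Omega(\log n/\log\log n)$.
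\end{corollary}

In particular, the question of~\cite{LW21} has a negative answer for deterministic exact oracles. We derive Theorem~\ref{thm:main} from a new exact oracle, through a general reduction (Theorem~\ref{thm:transfer}).

\begin{theorem}\label{thm:exact}
For every undirected planar graph on $n$ vertices and every integer $h\ge1$, there is an exact distance oracle with query time $2^{O(h)}$ and space $O(h^5n^{1+1/h})$.
\end{theorem}

By Theorem~\ref{thm:lower}, constant query time is impossible with space $n^{1+o(1)}$ when $w=\Theta(\log n)$. Our structures can be built in polynomial time, but we do not match the preprocessing times of, for example, \cite{LW21,MP26}.

\paragraph{Techniques}
The exact oracle builds on additively weighted Voronoi diagrams~\cite{Cab19,CDW17,GMWW18}, and on the idea of Long and Pettie~\cite{LoP21} of recursing on a constant number of candidates per level. Our recursion runs over intervals of a shortest-path separator~\cite{LT79,Tho04}. It is affordable because few distance patterns occur on an average interval, a fact that also underlies the multiple-source algorithm of Das et al.~\cite{DKPW22}. Shortest-path separators were combined with Voronoi diagrams, for another purpose, in~\cite{BGM25}. The main new tool is constant-time point location among arbitrary shortest paths.

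The reduction uses sparse covers, additive stretch, and exact oracles for small pieces as in~\cite{Som11,KST13}, net hierarchies as in~\cite{LW21}, and tables of approximate patterns as in~\cite{LP19,Le23}. What is new is that all polynomial costs in $1/\eps$, over all scales, are charged to one small separating set.

The lower bound adapts P\u{a}tra\c{s}cu's butterfly argument~\cite{Pat11}, in the style of cell sampling~\cite{PTW10}. Butterflies are far from planar, but we show that the shortest paths of a weighted cylindrical grid form a twisted butterfly of almost the same size as the grid.

\section{Preliminaries}

Input graphs are simple, undirected, planar and, without loss of generality, connected. Logarithms are binary. We \emph{triangulate} a graph by adding edges so long that no distance changes, and we make shortest paths unique by an infinitesimal perturbation. The perturbation only steers the preprocessing. Every length that the exact oracle stores is a signed sum of edge lengths, and we store its unperturbed value. Queries use these values only to form candidate answers, of which the least is returned.

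Three standard structures have linear size and constant worst-case query time: static dictionaries~\cite{FKS84}, lowest common ancestors~\cite{HT84}, and fusion trees for successor search among $O(w)$ keys~\cite{FW93}.

\subsection{Cells and Frames}

Let $T$ be a rooted spanning tree of a triangulation. The edges outside $T$ form a spanning tree $T^*$ of the dual graph, of maximum degree at most three. A \emph{cell} is a set $X$ of faces that is connected in $T^*$ and is left by at most three edges of $T^*$, its \emph{doors}. The fundamental cycle $C_e$ of a door $e$ separates the faces on the two sides of $e$ in $T^*$. Thus a path meets $C_e$ whenever its ends are incident to faces on different sides.

If $X$ has a door, its \emph{frame} $F(X)$ consists of the doors and the smallest subtree of $T$ containing their ends (compare~\cite{Tho04}). This subtree is a union of at most six subpaths of root paths. The frame is connected, has minimum degree at least two, and contains the cycles $C_e$ of the doors. Hence $X$ makes up exactly one face of $F(X)$. A vertex of a face of $X$ is \emph{inner} if it is not on $F(X)$. All faces at an inner vertex belong to $X$.

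\begin{lemma}\label{lem:cells}
(a) Given $m\ge1$ marked faces, we can mark at most $m$ more so that every component of $T^*$ minus the marked faces has at most two doors. These components and the single marked faces form a partition into $O(m)$ cells.

(b) For $B\ge1$, every cell $X$ can be partitioned into $O(B)$ cells, each of which is a single face or has at most $|X|/(2B)$ faces.
\end{lemma}
\begin{proof}
For (a), mark the nodes of degree three in the smallest subtree containing the marked faces. A component with three doors would contain such a node. For (b), root the subtree $X$. Repeatedly mark a lowest node whose remaining subtree has more than $|X|/(2B)$ nodes, and cut that subtree off. Also mark the faces of $X$ at its doors, and apply the argument for (a) within $X$.
\end{proof}

\subsection{Unions of Shortest Paths and Sources on a Face}

Assume that shortest paths are unique. A \emph{segment} is a shortest path or a single edge. Two shortest paths intersect in at most one subpath, so two segments intersect in at most two. Given a set of segments, a \emph{corner} is an end of a segment or of such a common subpath.

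\begin{lemma}\label{lem:union}
A union $M$ of $b$ segments in a plane graph has $O(b^2)$ corners and $O(b^2)$ faces. Every vertex of $M$ that is not a corner has degree two in $M$.
\end{lemma}
\begin{proof}
Each pair of segments contributes $O(1)$ corners. When the segments are added one by one, each meets the earlier ones in $O(b)$ subpaths and creates $O(b)$ faces. All segments through a vertex that is not a corner use the same two edges there.
\end{proof}

The next fact is the basis of multiple-source shortest-path algorithms~\cite{Kle05,DKPW22}. Let $c_1,\dots,c_k$ be distinct vertices in order around a face of an $N$--vertex plane graph, and let $T_i$ be the shortest-path tree directed away from $c_i$. For an interval $I\subseteq\{1,\dots,k\}$, let $\nu(I)$ count the directed edges that lie in some but not all $T_i$ with $i\in I$.

\begin{lemma}\label{lem:pivots}
Over any family of disjoint intervals, $\sum_I\nu(I)=O(N)$.
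\end{lemma}
\begin{proof}
The edge $x\to y$ lies in $T_i$ exactly if, in the shortest-path tree rooted at $y$, the vertex $x$ is a child of $y$ and $c_i$ is in its subtree. That subtree and the rest of the tree are disjoint and connected, so they cannot alternate around a face. Hence membership of $x\to y$ in $T_i$ changes at most twice as $i$ grows.
\end{proof}

\subsection{Separators, Sparse Covers, and Constant Stretch}

\begin{lemma}[Lipton and Tarjan~\cite{LT80}]\label{lem:sep}
For every $r\ge1$, an $n$--vertex planar graph has a set of $O(n/\sqrt r)$ vertices whose removal leaves components of at most $r$ vertices.
\end{lemma}

\begin{lemma}[Busch, LaFortune, and Tirthapura~\cite{BLT07}]\label{lem:cover}
There is a constant $c_0$ such that, for every integer $\rho\ge1$, every planar graph has a family of connected induced subgraphs, called \emph{clusters}, with the following properties. Every ball of radius $\rho$ lies in a cluster, every vertex lies in $O(1)$ clusters, and every cluster has diameter at most $c_0\rho$ in its own metric.
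\end{lemma}
The weighted form of this lemma follows from the unweighted one by subdividing edges.

\begin{lemma}[Le and Wulff-Nilsen~\cite{LW21}]\label{lem:const}
Every weighted undirected $n$--vertex planar graph has an $8$--approximate distance oracle with space $O(n)$ and query time $O(1)$.
\end{lemma}

\subsection{Balls and Labeled Ancestors}

We include proofs of two more facts of a known kind. The first is a variant of the VC-dimension bound of Chepoi, Estellon, and Vax\`es~\cite{CEV07}.

\begin{lemma}\label{lem:balls}
Membership in $m$ given balls splits the vertices of a planar graph into $O(m^4)$ classes.
\end{lemma}
\begin{proof}
By Sauer's lemma~\cite{Sau72}, it suffices to exclude five balls for which all $32$ memberships occur. Let them have centers $p_i$ and radii $t_i$. Assign each vertex $x$ to the least $i$ that minimizes $d(p_i,x)-t_i$. If $x$ is assigned to $i$, then by the triangle inequality so is every vertex on a shortest path from $x$ to $p_i$. Some vertex lies in ball $i$ only, so part $i$ is connected and contains $p_i$. Take a vertex that lies in balls $i$ and $j$ only. Its shortest paths to $p_i$ and $p_j$ stay within parts $i$ and $j$, again by the triangle inequality. Hence any two parts are adjacent, which gives a $K_5$ minor.
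\end{proof}

\begin{lemma}\label{lem:anc}
Let a forest of $m=O(n)$ nodes carry one-word labels that increase strictly towards the roots. With space $O(m)$, we can find in time $O(1)$ the ancestor of a given node that has a given label, provided it exists.
\end{lemma}
\begin{proof}
Call a node \emph{big} if its subtree has more than $\lambda=\ceil{\log m}+1$ nodes. The other nodes form subtrees of at most $\lambda$ nodes. Within each of these, store as bit masks the ancestors of every node and, in a dictionary, the nodes having each label. Intersecting two masks reveals the answer if it lies in the subtree.

The big nodes form a forest with at most $m/\lambda$ leaves, which we split into heavy paths. Each leaf keeps a fusion tree on the top labels of the $O(\lambda)$ heavy paths above it. Each node points to such a leaf below its lowest big ancestor. A successor search there identifies the heavy path of the answer, and a dictionary on pairs (path, label) gives the node.
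\end{proof}

\section{Point Location among Shortest Paths}\label{sec:loc}

In this section and the next, fix $h$ and let $B=\ceil{(10n)^{1/h}}$. The \emph{canonical intervals} are the nodes of the complete $B$--ary tree of depth $h$ on $\{0,\dots,B^h-1\}$. A trie on this tree supports predecessor search among $m$ keys with space $O(mBh)$ and time $O(h)$.

\begin{proposition}\label{prop:loc}
Let $G$ be a triangulation with $N\le n$ vertices and unique shortest paths. There is a shared structure of size $O(NBh^3)$, and for every union $M$ of $b\ge1$ segments a structure of size $O(b^3B^6h^3)$, with which the face of $M$ containing a given face of $G$ is found in time $O(h^2)$.
\end{proposition}

\subsection{Overview}

We descend through a hierarchy of cells until $M$ has no corner inside the current cell. What remains of $M$ is a constant number of bundles of non-crossing paths between two sides of the cell. Locating a face in a bundle amounts to intersecting two monotone functions, one given by the face and one by the bundle. We do this by table look-ups on coarse descriptions of the first function.

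\subsection{Definitions}

Let $T$ be a shortest-path tree of $G$ and let $X$ be a cell with a door. Glue the triangles of $X$ along the edges not in $F(X)$. Since $F(X)$ is connected, this gives a triangulated disk bounded by a simple cycle, the \emph{polygon} of $X$. Since $F(X)$ has no vertex of degree one, distinct edges at a vertex of the polygon come from distinct edges of $G$. Therefore a path of the polygon that comes from a shortest path of $G$ is the unique shortest path between its ends in the polygon. We break any other ties by a further perturbation.

The boundary traverses each edge of $F(X)$ at most twice, and $F(X)$ has $O(1)$ vertices of degree above two. So the boundary vertices can be partitioned into $O(1)$ boundary subpaths that are shortest paths. We call these the \emph{sides}.

Fix two sides, numbered so that the boundary visits $a_p,\dots,a_1$ and then $c_1,\dots,c_q$. Let $P(i,j)$ be the shortest path from $a_i$ to $c_j$ in the polygon. Let $\Gamma(i,j)$ be the boundary path from $a_i$ through $a_1$ and $c_1$ to $c_j$. Let $D(i,j)$ be the set of triangles enclosed by the sum of these two paths modulo two. By parity:
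\begin{itemize}
\item[$(\ast)$] If a dual path from a triangle $f$ crosses no edge of $P(i,j)$ and ends by leaving the polygon through an edge $e$, then $f\in D(i,j)$ if and only if $e\in\Gamma(i,j)$.
\end{itemize}
Such a dual path always exists, because $P(i,j)$ contains no cycle.

\begin{claim}\label{cl:mono}
If $i\le i'$ and $j\le j'$, then $D(i,j)\subseteq D(i',j')$.
\end{claim}
\begin{proof}
The ends of $P(i,j)$ lie in the closed region formed by $P(i',j')$, $\Gamma(i',j')$ and $D(i',j')$. The path stays in this region, since otherwise it would leave $P(i',j')$ and meet it again. By $(\ast)$, a triangle outside $D(i',j')$ has a dual path out of the polygon that avoids the region. That path crosses neither $P(i,j)$ nor $\Gamma(i,j)$.
\end{proof}

Let $\phi_f(i)$ be the least $j$ with $f\in D(i,j)$, or $q+1$ if there is none. By Claim~\ref{cl:mono}, $\phi_f$ is non-increasing, and $f\in D(i,j)$ holds exactly if $\phi_f(i)\le j$. Extend $\phi_f$ to $\{0,\dots,B^h-1\}$ by repeating its first and last values. A \emph{profile} is a canonical interval $I$ together with a non-constant restriction $\phi_f|_I$.

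\begin{claim}\label{cl:profiles}
There are $O(|X|h)$ distinct profiles.
\end{claim}
\begin{proof}
Consider an interval $I\subseteq\{1,\dots,p\}$ and the shortest-path trees $T_i$ of the polygon rooted at $a_i$, $i\in I$. From the dual tree of one of them, delete the at most $\nu(I)$ edges that belong to another. No remaining edge lies on a path $P(i,j)$ with $i\in I$.

At most $\nu(I)$ components avoid the outer face, and in each of them all triangles have the same $\phi_f|_I$. For a triangle in the remaining component, $(\ast)$ shows that $\phi_f|_I$ depends only on the edge $e$ through which its tree path reaches the outer face. It is constant unless $e=a_ia_{i+1}$ with $i,i+1\in I$. So $I$ carries at most $\nu(I)+|I|$ non-constant restrictions. Now apply Lemma~\ref{lem:pivots} at each depth, to the canonical intervals intersected with $\{1,\dots,p\}$.
\end{proof}

\subsection{Searching a Chain}

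A \emph{chain} is a sequence $(i_1,j_1),\dots,(i_m,j_m)$ that is non-decreasing in both coordinates. A triangle $f$ \emph{fails} the pair $(i,j)$ if $\phi_f(i)>j$. The failed pairs form a prefix of the chain, whose length is the \emph{rank} of $f$.

\begin{lemma}\label{lem:chain}
There is a shared structure of size $O(|X|Bh^2)$, and for every chain of length $m\ge1$ a structure of size $O(mB^5h^2)$, with which the rank of a given triangle is found in time $O(h^2)$.
\end{lemma}
\begin{proof}
For each child of its interval, a profile stores a pointer to the restricted profile, or the value if the restriction is constant. Each triangle stores the same information for the root interval. For the chain, let $\psi(i)=\max\{j_s:i_s\le i\}$, where $\max\emptyset=0$. This function is non-decreasing.

\paragraph{Outer search} We descend through canonical intervals $I$, starting at the root. The invariant is that $f$ fails all pairs with $i_s$ to the left of $I$ and none with $i_s$ to the right. If $I$ contains no $i_s$, or if $\phi_f$ is constant on $I$, then three predecessor searches in the sorted sequences $(i_s)$ and $(j_s)$ give the rank.

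Otherwise let $e_1<\dots<e_B$ be the right ends of the children of $I$, and put $x_l=\phi_f(e_l)$ and $y_l=\psi(e_l)$. Move to the child with the least $l$ such that $x_l\le y_l$, or to the last child if there is no such $l$. The invariant is preserved by the following two implications:
\begin{align*}
x_l>y_l\text{ and }i_s\le e_l&\quad\Longrightarrow\quad\phi_f(i_s)\ge x_l>y_l\ge j_s,\\
x_l\le y_l\text{ and }i_s>e_l&\quad\Longrightarrow\quad\phi_f(i_s)\le x_l\le y_l\le j_s.
\end{align*}
It remains to find this child in time $O(h)$.

\paragraph{Inner search} The \emph{sketch} of a vector at a non-leaf canonical interval $J$ records, for each coordinate, whether it is below $J$, above $J$, or in which child of $J$ it lies. We descend through intervals $J$ from the root, with the invariant that $x_l,y_l\in J$ for some $l$.

Since $x$ is non-increasing and $y$ is non-decreasing, the invariant implies that no index has both its values below $J$ or both above $J$. So the sketches of $x$ and $y$ decide whether $x_l\le y_l$, except when the two values lie in the same child of $J$. By monotonicity, this child $J'$ is the same for all exceptional indices. If there is no exceptional index, or if $J'$ is a leaf, all comparisons are decided and we know the result. Otherwise we move to $J'$.

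\paragraph{Tables} For fixed $I$ and $J$, the sketch of $x$ is determined by $O(B^2)$ tests of the form $f\in D(i,j)$. Their outcomes are the same for all triangles in one face of the union of the corresponding paths $P(i,j)$ and the boundary. By Lemma~\ref{lem:union}, only $O(B^4)$ sketches occur, and we number them.

Every visited $J$ contains a coordinate of $x$ and a coordinate of $y$. A profile determines $x$, and it stores in a dictionary its sketch numbers for the at most $Bh$ intervals $J$ containing a coordinate of $x$. The chain stores a table for each of the at most $mh$ non-leaf intervals $I$ containing some $i_s$ and each of the at most $Bh$ intervals $J$ containing a coordinate of $y$. This table maps a sketch number to the result or to $J'$. A step of the inner search now takes constant time. The space bounds follow from these counts and Claim~\ref{cl:profiles}.
\end{proof}

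\subsection{Preprocessing and Query Algorithms}

\begin{proof}[Proof of Proposition~\ref{prop:loc}]
Starting from the set of all faces, apply Lemma~\ref{lem:cells}(b) recursively until all cells are single faces. The depth is at most $h$, and every face lists the cells containing it. For every pair of sides of every non-root cell, build the shared structure of Lemma~\ref{lem:chain}. The total size is $O(NBh^3)$.

Given $M$, select one face at each corner and one face along each segment that is a single edge. A cell is \emph{hot} if it contains a selected face, and \emph{cold} otherwise. A query descends through the cells containing the given face, and stops at the first one that is cold or a single face. The possible stopping cells are children of hot cells, so there are $O(b^2hB)$ of them, and we keep them in a dictionary. For a single face we store the answer.

Let $X$ be a cold stopping cell. No inner vertex of $X$ is a corner, and no single-edge segment is an interior edge of its polygon. By Lemma~\ref{lem:union}, the edges of $M$ in the interior of the polygon form internally disjoint \emph{chords}. Each chord is a subpath of a shortest-path segment and meets the boundary exactly in its two ends. A shortest path meets $F(X)$ in $O(1)$ subpaths, so there are $O(b)$ chords. They cut the polygon into $O(b)$ regions, each contained in one face of $M$.

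By uniqueness of shortest paths, the ends of a chord lie on different sides. The chords between two given sides are thus paths $P(i,j)$. Their index pairs form a chain, because chords do not cross. We apply Lemma~\ref{lem:chain} to each of these $O(1)$ chains. The ranks of a triangle tell on which side of every chord it lies, and hence determine its region. A dictionary maps the tuple of ranks to the face of $M$. This takes time $O(h^2)$, and space $O(bB^5h^2)$ per stopping cell.
\end{proof}

\section{An Exact Distance Oracle with Constant Query Time}

We prove Theorem~\ref{thm:exact}. The main step handles the paths that meet one given shortest path.

\begin{proposition}\label{prop:path}
Let $Q=c_1\dots c_k$ be a shortest path in a planar graph $G$ with $N\le n$ vertices. There is a structure of size $O(NB^9h^4)$ that, given $u$ and $v$, returns $\min_i\{d(u,c_i)+d(c_i,v)\}$ in time $O(3^hh^2)$.
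\end{proposition}

\subsection{Preprocessing Algorithm}

If $k\le2$, we store all distances to $Q$. Otherwise we triangulate $G$ and make shortest paths unique, keeping $Q$ shortest. Cut $G$ open along $Q$, duplicating the edges and internal vertices of $Q$. In the resulting graph $G'$, two copies $c^\sigma_1\dots c^\sigma_k$ of $Q$, for $\sigma\in\{0,1\}$, bound a new face. Put $f^\sigma_u(i)=d_{G'}(u,c_i^\sigma)$, using any fixed copy of $u$ if $u\in Q$. A shortest path from $u$ to $c_i$ follows $Q$ once it has reached $Q$. Together with the triangle inequality, this gives
\begin{equation}\label{eq:f}
d(u,c_i)=\min_\sigma f_u^\sigma(i)\qquad\text{and}\qquad|f_u^\sigma(i)-f_u^\sigma(j)|\le d(c_i,c_j).
\end{equation}

In this section we intersect canonical intervals with $\{1,\dots,k\}$ and drop the empty ones. A \emph{pattern} is a pair $(I,\alpha)$, where $I$ is a canonical interval and $\alpha=f_u^\sigma|_I-f_u^\sigma(\min I)$ for some $u$ and $\sigma$.

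\begin{claim}\label{cl:patterns}
There are $O(Nh)$ distinct patterns.
\end{claim}
\begin{proof}
Fix $\sigma$ and $I$, and consider the shortest-path trees of $G'$ rooted at $c_i^\sigma$, $i\in I$, with ties broken by a further perturbation. The directed edges common to all of them form a spanning forest with at most $1+\nu(I)$ components. Along such an edge, the distances from all these roots grow by the same amount. So each component gives one pattern. Apply Lemma~\ref{lem:pivots} at each depth.
\end{proof}

For each child $I'$ of $I$, the pattern $(I,\alpha)$ stores the \emph{offset} $\alpha(\min I')$ and a pointer to the \emph{child pattern} $(I',\alpha|_{I'}-\alpha(\min I'))$. For both values of $\sigma$, each vertex $u$ stores $f_u^\sigma(1)$ and its pattern on the root interval. By adding offsets and using~\eqref{eq:f}, we can compute any $d(u,c_i)$ in time $O(h)$.

For a pattern $(I,\alpha)$, let $\val(v)=\min_{i\in I}\{\alpha(i)+d(c_i,v)\}$. An index attaining the minimum is \emph{optimal} for $v$.

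\begin{claim}\label{cl:three}
For each pattern with a non-leaf interval $I$ there is a structure of size $O(B^9h^3)$ that, given $v$, finds in time $O(h^2)$ at most three children of $I$, one of which contains an optimal index.
\end{claim}
\begin{proof}
We may assume that $I$ has at least two children. Let $Q_I$ be the subpath of $Q$ indexed by $I$. By~\eqref{eq:f}, $\val(c_i)=\alpha(i)$ for $i\in I$. Every vertex $v\notin Q_I$ has a neighbor $v'$ such that $\val(v)-\val(v')$ is the length of $vv'$. Choose one as the parent of $v$. Following parents from $v$ leads to some $c_i\in Q_I$, along a path of length $\val(v)-\alpha(i)\le d(c_i,v)$. So this path is shortest and $i$ is optimal for $v$. Color $v$ by the child of $I$ containing $i$; a vertex $c_i\in Q_I$ is colored according to its own index.

The parent edges and $Q_I$ form a spanning tree, which we root at an end of $Q_I$. Every root path is a union of two shortest paths. Fewer than $B$ tree edges join different colors. Mark the faces on both sides of these edges, and take the $O(B)$ cells of Lemma~\ref{lem:cells}(a).

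The vertices of each cell have at most three colors. This is clear for a single face. For an unmarked component, glue its triangles along the dual-tree edges inside it. The result is a disk with all its vertices on the boundary. The boundary consists of at most two doors and of tree edges with equally colored ends, so at most two colors occur.

The union $M$ of the frames of all cells consists of $O(B)$ segments, and each face of $M$ lies in one cell. We store the colors of that cell with the face, and build the structure of Proposition~\ref{prop:loc} for $M$. A query locates any face of $G$ incident to $v$.
\end{proof}

\paragraph{Space requirements} All patterns use the same shared structure of Proposition~\ref{prop:loc}. By Claims~\ref{cl:patterns} and~\ref{cl:three}, the total size is $O(NB^9h^4)$.

\subsection{Query Algorithm}

\begin{tabbing}
{\bf search} $(I,\alpha,v)$\\
\qquad\={\sc If} $I=\{i\}$ is a leaf, return $d(c_i,v)$\\
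\>find at most three children of $I$ by Claim~\ref{cl:three}\\
\>{\sc For Each} of them, with child pattern $(I',\alpha')$\\
\>\qquad\=compute $\alpha(\min I')+{}${\bf search}$(I',\alpha',v)$\\
\>return the least of these values
\end{tabbing}
By induction, {\bf search} returns $\val(v)$. It makes $O(3^h)$ calls, each taking time $O(h^2)$. For both values of $\sigma$, we run it on the root pattern of $u$ and add $f_u^\sigma(1)$. By~\eqref{eq:f}, the smaller result is the required minimum. This proves Proposition~\ref{prop:path}.

\subsection{From One Path to All Distances}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
We may assume $h=O(\log n)$. We process connected subgraphs $H$ recursively, starting with $G$. If $H$ has $N\le3$ vertices, we store its distances. Otherwise we triangulate it, take a shortest-path tree, and partition all faces into $O(B)$ cells by Lemma~\ref{lem:cells}(b). The vertices of each frame are covered by at most six root paths, and we apply Proposition~\ref{prop:path} in $H$ to each of these. Every vertex records a cell that contains one of its faces.

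For each cell, we recurse on the components of the subgraph of $H$ induced by its inner vertices. These subgraphs are vertex-disjoint. A single face has no inner vertex, and any other cell $X$ has at most $|X|\le N/B$. So the depth is at most $h$, and the space is $O(nB^{10}h^5)$.

A query $(u,v)$ visits the subgraphs that contain both vertices. In each, it queries the at most six paths of the cell recorded by $u$, or reads the stored distance. It returns the least result. No result is below $d(u,v)$. Consider a shortest $u$--$v$ path and the deepest subgraph that contains all of it. Either that subgraph stores its distances, or the path meets the frame of the cell of $u$, since otherwise it would lie in a child subgraph. So some result equals $d(u,v)$.

The time is $O(3^hh^3)$. Using $10h$ in place of $h$ gives $B^{10}=O(n^{1/h})$ and the stated bounds.
\end{proof}

\section{$(1+\eps)$--Approximate Distance Oracle}

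\subsection{Overview}

We show that approximate distances in a graph of any size reduce to exact distances in graphs of size polynomial in $1/\eps$, with constant overhead.

\begin{theorem}\label{thm:transfer}
There is an integer constant $c$ with the following property. Let $\eps\in(0,1)$ and $R=\ceil{(2/\eps)^c}$. Suppose that every planar graph with $m\le R$ vertices and lengths at most $R$ has an exact oracle with space $sm$ and query time $q$ on a RAM with words of $O(\log R)$ bits. Then every $n$--vertex planar graph has a $(1+\eps)$--approximate oracle with space $O(n+ns\log(R)/w)$ and query time $O(q)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:exact} with parameter $2ch$ gives $s=O(h^5\eps^{-1/(2h)})$ and $q=2^{O(h)}$. Moreover, $\log R=O(h\eps^{-1/(2h)})$.
\end{proof}

Using instead the exact oracle with $s=\log^{2+o(1)}R$ and $q=R^{o(1)}$ from~\cite{LoP21} gives the other approximate oracle listed in Table~\ref{tab}.

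To prove Theorem~\ref{thm:transfer}, we remove a small set $Z$ of vertices so that only small components remain. Exact oracles handle the shortest paths that avoid $Z$. For paths through $Z$ we use the following structure, whose size, apart from the labels, depends only on the number of terminals and the precision. It is constructed in Section~\ref{sec:add}.

\begin{proposition}[Additive stretch]\label{prop:add}
Let $H$ be a planar graph with positive real lengths, diameter at most an integer $\Lambda\ge2$, and $k\ge1$ terminals. There are vertex labels of $O(1)$ words and a structure of $O(k\Lambda^{25})$ words with the following property. From the labels of $x$ and $y$ and the structure, we can compute in time $O(1)$ a number between $d_H(x,y)$ and $\min_z\{d_H(x,z)+d_H(z,y)\}+20$, where $z$ ranges over the terminals. If $k\le2$, the labels alone suffice.
\end{proposition}

\subsection{Preprocessing Algorithm}

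Let $L$ be the least power of two that is at least $\max\{256/\eps,3c_0\}$. Put $\Delta_i=L^i$ for \emph{levels} $i\ge-1$, and $r=L^{150}$. Let $Z$ be the set given by Lemma~\ref{lem:sep}, so $|Z|=O(n/L^{75})$; if $r\ge n$, take $Z=\emptyset$. Choose $c$ so that $R\ge2rL^2$.

For a vertex set $Y$, define nested \emph{nets} as follows. Let $Y_{-1}=Y$, and let $Y_i$ be a maximal subset of $Y_{i-1}$ with pairwise distances greater than $\Delta_i$. Give each point of $Y_{i-1}$ a nearest point of $Y_i$ as its parent. The ancestor $y^{(i)}\in Y_i$ of $y\in Y$ satisfies $d(y,y^{(i)})\le2\Delta_i$. Call a pair $(y,i)$ with $y\in Y_i$ \emph{active} if another point of $Y_i$ is within distance $\Delta_{i+3}$ of $y$.

\begin{claim}\label{cl:active}
There are at most $8|Y|$ active pairs.
\end{claim}
\begin{proof}
Fix $i$. Charge an active $y\notin Y_{i+4}$ to itself, and an active $y\in Y_{i+4}$ to another point of $Y_i$ within distance $\Delta_{i+3}$. Points of $Y_{i+4}$ are more than $2\Delta_{i+3}$ apart. So only points of $Y_i\setminus Y_{i+4}$ are charged, each at most twice. Now sum over $i$.
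\end{proof}

We build nets for $Y=V$ and, separately, for $Y=Z$.

\begin{tabbing}
{\bf preprocess} $G=(V,E)$\\
build the $8$--approximate oracle of Lemma~\ref{lem:const}\\
{\sc For Each} level $i$ that has an active pair of $V$\\
\qquad\={\em (i) Paths that avoid $Z$}\\
\>obtain $G_i$ from $G-Z$ as follows:\\
\>\qquad\=delete edges longer than $2\Delta_{i+2}$ and replace each other length $\ell$ by $\floor{r\ell/\Delta_i}$\\
\>\>contract edges of length zero, drop loops, and keep the shortest of parallel edges\\
\>build an exact oracle for each component of $G_i$ that has an edge\\
\>{\em (ii) Paths through $Z$}\\
\>compute the clusters of Lemma~\ref{lem:cover} for $G$ and $\rho=3\Delta_{i+2}$\\
\>{\sc For Each} cluster $H$ that meets $Z_i$\\
\>\>apply Proposition~\ref{prop:add} with unit length $\Delta_i$, $\Lambda=L^3$, and terminals $Z_i\cap H$\\
\>{\em (iii) Records}\\
\>{\sc For Each} active pair $(x,i)$ of $V$, store\\
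\>\>the component and the image of $x$ in $G_i$, if $x\notin Z$\\
\>\>the clusters that contain $x$ and meet $Z_i$, with the label of $x$ in each
\end{tabbing}
Labels outside these records are discarded. The active pairs of $V$ inherit a forest structure from the nets. We attach every $u\in V$, with label $-2$, below its lowest active pair $(u^{(i)},i)$, and label the pairs by their levels. Lemma~\ref{lem:anc} then finds the record of $(u^{(i)},i)$ from $u$ and $i$ in constant time, whenever this pair is active.

\paragraph{Space requirements} By Claim~\ref{cl:active}, the records and the forest take space $O(n)$.

An edge of length $\ell$ survives in $G_i$ only if $\Delta_i/r\le\ell\le2\Delta_{i+2}$, which holds for $O(1)$ levels. So the components that get an oracle have $O(n)$ vertices in total. Each has at most $r\le R$ vertices and lengths at most $2rL^2\le R$. We concatenate their oracles into one bit string of length $O(ns\log R)$. Each step of their query algorithms can be simulated in constant time.

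A cluster at level $i$ has diameter at most $3c_0\Delta_{i+2}\le\Delta_{i+3}$. With one terminal it needs only labels. With more, every terminal forms an active pair of $Z$, and each such pair occurs in $O(1)$ clusters. By Claim~\ref{cl:active}, step (ii) takes space $O(|Z|L^{75})=O(n)$ over all levels.

\subsection{Query Algorithm}

\begin{tabbing}
{\bf query} $(u,v)$, where $u\ne v$\\
\qquad\=obtain an $8$--approximation $\tilde d$, and let $i$ satisfy $\Delta_{i+1}\le\tilde d<\Delta_{i+2}$\\
\>fetch the records of $x=u^{(i)}$ and $y=v^{(i)}$ at level $i$\\
\>{\em (i)} {\sc If} $x$ and $y$ have images in the same component of $G_i$\\
\>\qquad\=form the estimate $(\Delta_i/r)\,d_{G_i}(x,y)+\Delta_i$\\
\>{\em (ii)} {\sc For Each} cluster listed in both records\\
\>\>form the estimate of Proposition~\ref{prop:add}, multiplied by $\Delta_i$\\
\>return the least estimate plus $4\Delta_i$
\end{tabbing}

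\paragraph{Running time} We have $\Delta_{i+1}/8\le d(u,v)<\Delta_{i+2}$ and $|d(x,y)-d(u,v)|\le4\Delta_i$. Therefore $0<d(x,y)\le2\Delta_{i+2}$, so both pairs are active and their records exist. The level $i$ is obtained from the most significant bit of $\tilde d$ in constant time~\cite{FW93}. Apart from one exact query, everything takes time $O(1)$.

\paragraph{Stretch analysis} A simple path in $G-Z$ has fewer than $r$ edges, so rounding shortens it by less than $\Delta_i$. Hence estimate (i) is at least $d(x,y)$, and it is at most $d(x,y)+\Delta_i$ if a shortest $x$--$y$ path avoids $Z$.

The estimates (ii) are also at least $d(x,y)$. Suppose that a shortest $x$--$y$ path contains $z\in Z$. A detour from $z$ to its ancestor in $Z_i$ adds at most $4\Delta_i$. The resulting walk stays within distance $3\Delta_{i+2}$ of $x$, so it lies in one cluster. The estimate of that cluster is at most $d(x,y)+24\Delta_i$.

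In both cases the answer lies between $d(u,v)$ and $d(u,v)+32\Delta_i\le(1+256/L)\,d(u,v)\le(1+\eps)\,d(u,v)$. This proves Theorem~\ref{thm:transfer}.

\section{Additive Stretch for Paths through Terminals}\label{sec:add}

We prove Proposition~\ref{prop:add}, writing $d$ for $d_H$. As in the application, $k$ and $\Lambda$ fit into $O(1)$ words. If $k\le2$, a label lists the distances to the terminals, rounded up. So let $k\ge3$.

\subsection{Preprocessing Algorithm}

Triangulate $H$ and take a shortest-path tree. Mark one face at each terminal, and form the $O(k)$ cells of Lemma~\ref{lem:cells}(a). Give every vertex a \emph{home}, a cell containing one of its faces.

For a door $e$, let $d_e(x,y)=\min_{a\in C_e}\{d(x,a)+d(a,y)\}$. The vertices of $C_e$ lie on two paths of length at most $\Lambda$. Choose $O(\Lambda)$ \emph{portals} on $C_e$ so that each vertex of $C_e$ is within distance one of a portal. The \emph{$e$--type} of $x$ is the vector of the numbers $\ceil{d(x,p)}$ over these portals $p$. It is determined by membership in $O(\Lambda^2)$ balls, so by Lemma~\ref{lem:balls} there are $O(\Lambda^8)$ types. We number them and tabulate, for every pair of types,
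\[
t_e(x,y)=\min_p\{\ceil{d(x,p)}+\ceil{d(y,p)}\},\qquad\text{which satisfies}\qquad d_e(x,y)\le t_e(x,y)\le d_e(x,y)+4.
\]

Group the vertices by their home and by their types for its at most three doors. This gives $O(k\Lambda^{24})$ groups. Each group stores its home and these types, and has a representative. The label of $x$ names its group, whose representative we denote by $\hat x$.

The cells and doors form a tree of maximum degree at most three. Split it recursively at balanced edges. This gives a binary \emph{decomposition tree} of depth $O(\log k)$, with cells as leaves and doors as internal nodes, which we prepare for lowest common ancestor queries. For every ancestor $e$ of its home, a group stores the number of the $e$--type of its representative, in a packed array indexed by depth.

\paragraph{Space requirements} An array has $O(\log k\log\Lambda)$ bits, and thus $O(\log\Lambda)$ words. The tables have $O(k\Lambda^{16})$ entries. The total is $O(k\Lambda^{25})$.

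\subsection{Query Algorithm}

If $x$ and $y$ have the same home $X$, return the least $t_e(x,y)$ over the doors $e$ of $X$. This is at least $d(x,y)$. Every terminal $z$ is incident to a face outside $X$: its marked face or, if $X$ is that face, any other. So a shortest path from $x$ to $z$ meets $C_e$ for some door $e$, and $t_e(x,y)\le d(x,z)+d(z,y)+4$.

If the homes differ, let $e$ be their lowest common ancestor in the decomposition tree, and return $t_e(\hat x,\hat y)+8$. To bound the error, let $e'$ be the door of the home of $x$ that leads towards the home of $y$. All paths from $x$ or $\hat x$ to $y$ meet $C_{e'}$, and $t_{e'}(x,y)=t_{e'}(\hat x,y)$. Hence $|d(x,y)-d(\hat x,y)|\le4$, and in the same way $|d(\hat x,y)-d(\hat x,\hat y)|\le4$. Since $e$ separates the two homes, $d(\hat x,\hat y)=d_e(\hat x,\hat y)$. The answer therefore lies between $d(x,y)$ and $d(x,y)+20$.

Both cases take constant time, which proves Proposition~\ref{prop:add}.

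\section{Lower Bound}

\subsection{Overview}

We prove Theorem~\ref{thm:lower}; in this section, cells are memory cells. We hide bits in the lengths of a grid, as in the labeling lower bounds of~\cite{GPPR04}. The shortest paths of our grid are governed by an order on the columns, like the digital segments of~\cite{CPS12}, and a distance reveals the sum of the bits along such a path. If queries were fast, a small set of cells would determine more linearly independent sums than it has bits.

Assume $n\ge8$ and $\eps\le1$. Let $\mu=\min\{n,1/\eps\}$, $\sigma=Sw/n$, and $B=\ceil{\sigma}^4$, so that $B\ge w^4$. Let $g\ge0$ be the largest integer for which $k=gB^{g+1}$ satisfies $(k+1)^4\le\mu$. Then $g+1=\Omega(\log\mu/\log\sigma)$. Since $t\ge1$, it suffices to refute the assumption $t\le g/4$, which we make from now on.

Put $N=\floor{n/(k+1)}$ and $P=B^gN$. We will use
\begin{equation}\label{eq:par}
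N>k,\qquad 4g\le\log\mu\le w,\qquad tP\le n\le4kN=4gBP.
\end{equation}

\subsection{The Graph}

Define sequences of \emph{prices} as follows. For $1\le j\le g$, the block $A_j$ lists the $B^j$ multiples of $B^{g-j}$ in $[0,B^g)$ in increasing order. Let $W_0$ be empty, and let $W_j$ consist of $B$ repetitions of $W_{j-1}A_j$. By induction $W_j$ has length $jB^{j+1}$. So $W_g$ has length $k$, and it contains $B^{g-j}$ copies of $W_j$. Write $\pi(x)$ for its $x$-th entry.

The vertices are the pairs $(x,y)$ with \emph{column} $x\in\{0,\dots,k\}$ and \emph{row} $y\in\mathbb Z_N$. \emph{Gap} $x$ lies between columns $x-1$ and $x$ and has price $\pi(x)$. For each row $y$, it contains
\begin{itemize}
\item a straight edge from $(x-1,y)$ to $(x,y)$, of length $k^3$, and
\item a diagonal edge $e$ from $(x-1,y)$ to $(x,y+1)$, of length $k^3+(k+1)\pi(x)+z_e$.
\end{itemize}
Here $z\in\{0,1\}^{kN}$ is arbitrary. Drawing the columns on concentric circles shows that the graph is planar. All lengths are at most $n$, and we add pendant vertices to reach exactly $n$ vertices.

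The $B^g$ columns at which a copy of $W_0$ sits are called \emph{slots}. A \emph{route} is given by a slot, a row, and a threshold $\theta\in\{0,\dots,B^g-1\}$. It runs from that vertex to column $k$, and takes the diagonal edge exactly in the gaps of price at most $\theta$. Routes do not depend on $z$.

\begin{claim}\label{cl:route}
The oracle's answer for the two ends of a route determines the sum of the bits $z_e$ along the route.
\end{claim}
\begin{proof}
Suppose that the route crosses $m$ gaps. Prices are below $k$, so its length is at most $(m+1)k^3$. A path between the same ends that ever moves left has at least $m+2$ edges and is longer. Any other path between them uses as many diagonals as the route, because $N>k$. If it uses a different set of gaps, its total price is greater by at least one. This costs at least $k+1$, while the bits save at most $k$. So the route is shortest. Its length is an integer below $(k+1)^4\le1/\eps$, and rounding the answer down recovers it.
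\end{proof}

\subsection{A Twisted Butterfly}

We describe routes by a directed graph with layers $0,\dots,g$. A node of layer $j$ is a triple $(\omega,\tau,y)$, where $\omega$ is a copy of $W_j$, $0\le\tau<B^j$, and $y$ is a row. Each layer has $P$ nodes. A route \emph{visits} this node if its slot belongs to $\omega$, if $\floor{\theta/B^{g-j}}=\tau$, and if it is in row $y$ at the right end of $\omega$. All prices in $W_j$ are multiples of $B^{g-j}$, so $\tau$ determines in which gaps of $\omega$ the route takes a diagonal.

A node $(\omega,\tau,y)$ of layer $j-1$ has one arc for each $\tau'$ with $\floor{\tau'/B}=\tau$. The arc leads to $(\omega',\tau',y')$, where $\omega'$ is the copy of $W_j$ containing $\omega$. The difference $y'-y$ is the number of gaps of price at most $\tau'B^{g-j}$ between the right ends of $\omega$ and $\omega'$. Given the head of an arc, each of the $B$ choices of $\omega$ determines one tail. So consecutive layers form a $B$--regular bipartite graph. Paths from layer $0$ to layer $g$ correspond bijectively to routes, with each arc choosing the next digit of $\theta$.

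\begin{claim}\label{cl:rank}
Routes that use pairwise different arcs into layer $j$ have linearly independent incidence vectors on the diagonal edges.
\end{claim}
\begin{proof}
Consider only the diagonal edges in copies of $A_j$. Order them by copy from left to right, then by decreasing price, then by row. Let a route use the arc from $(\omega,\tau,y)$ with choice $\tau'$. The first copy of $A_j$ that it crosses is the one directly after $\omega$. It enters this copy in row $y$ and takes diagonals in exactly its first $\tau'+1$ gaps. The last of these diagonals starts in row $y+\tau'$, and it is the first edge of the route in our order. This edge determines $\omega$, $\tau'$ and $y$, and hence the arc. Vectors with distinct first nonzero positions are independent.
\end{proof}

\subsection{Counting Argument}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
A \emph{batch} is a choice of a perfect matching between each two consecutive layers. It decomposes into $P$ routes. By the theorem of Egorychev and Falikman~\cite{Ego81,Fal81}, a doubly stochastic $P\times P$ matrix has permanent at least $P!/P^P\ge\ee^{-P}$. So there are at least $(B/\ee)^{gP}$ batches.

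Fix $z$. The queries for the routes of one batch probe at most $tP\le S$ cells. By averaging, some set of $tP$ cells contains all probes of at least
\[
(B/\ee)^{gP}\Big/\binom{S}{tP}\ \ge\ (B/\ee)^{gP}B^{-2tP}\ \ge\ (\sqrt B/\ee)^{gP}
\]
batches. Here we used $t\le g/4$ and $\ee S/(tP)\le\ee\sigma B\le B^2$, which follows from~\eqref{eq:par}. Choose such a set, and call its addresses and contents the \emph{certificate} of $z$. A route is \emph{resolved} if its query probes only these cells. By simulating the query algorithm, we can tell from the certificate alone which routes are resolved and what their answers are.

Let $U$ be the number of arcs used by resolved routes. A batch picks one outgoing arc at each of the $gP$ nodes outside the last layer. By the inequality of arithmetic and geometric means, at most $(U/(gP))^{gP}$ batches consist of resolved routes. Hence $U/g\ge P\sqrt B/\ee\ge Pw^2/\ee$, and resolved routes use at least this many arcs into some layer.

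By Claims~\ref{cl:route} and~\ref{cl:rank}, the certificate determines the values of at least $Pw^2/\ee$ independent linear forms in $z$. An affine subspace of codimension $\rho$ contains at most a $2^{-\rho}$ fraction of all $0$--$1$ vectors. So at least $2^{Pw^2/\ee}$ different certificates occur as $z$ varies. However, $t\le g/4\le w/16$, and the number of certificates is at most
\[
(S2^w)^{tP}\le2^{2wtP}\le2^{Pw^2/8}.
\]
This contradiction proves $t>g/4$.
\end{proof}

\section{Conclusion}

For undirected planar graphs, constant query time costs an arbitrarily small power of $1/\eps$ in bits per vertex beyond linear space, or an arbitrarily small power of $n$ for exact distances. Some power is necessary in both cases.

The precise tradeoff remains open. With space $n^{1+1/h}$, our bounds on the exact query time are $2^{O(h)}$ and, for $h\le\log n/\log\log n$, $\Omega(h)$. In particular, we do not know whether space $n\log^{O(1)}n$ allows polylogarithmic query time. By Theorem~\ref{thm:transfer}, a positive answer would give approximate oracles with space--time product $n\log^{O(1)}(2/\eps)$. It would also be interesting to obtain near-linear preprocessing time, and to extend Theorem~\ref{thm:exact} to directed graphs, where two shortest paths may cross many times.

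\end{document}
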